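\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate,url}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{theorem}{section} \numberwithin{equation}{section}

\newcommand{\mfa}{\mathfrak{a}}
\newcommand{\mff}{\mathfrak{f}}
\newcommand{\mfp}{\mathfrak{p}}
\newcommand{\mfs}{\mathfrak{s}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathcal{N}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
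\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\tr}{tr}
\newcommand{\rd}{\textnormal{rd}}

\begin{document}
\title[Galois representations of small conductor]
{On the number of large degree Galois representations of small conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the number of irreducible Artin representations of a number field
$K$ with degree $r$ and conductor at most $Q$, unconditionally and uniformly
in $K$, $r$ and $Q$. For a fixed field and bounded root conductor the bound is
$\exp(r^{2+o(1)})$ in general, and $\exp(r^{1+o(1)})$ when $r$ has no large
prime factor. The latter exponent is optimal. The previous bound, due to Rouse
and Thorne, was $\exp(O(r^5))$ and assumed the Artin Conjecture and the
Generalized Riemann Hypothesis. We also show that there are only
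$\exp(n^{o(1)})$ solvable Galois fields of degree at most $n$ and bounded root
discriminant.
\end{abstract}
\maketitle

\section{Introduction}
Write $D_K$ for the absolute value of the discriminant of a number field $K$,
and $\rd_K=D_K^{1/[K:\Q]}$ for its \emph{root discriminant}. Minkowski showed
that $\rd_K$ is bounded away from $1$ for $K\neq\Q$, and much better constants
are now known (see Odlyzko's survey \cite{O}). In the other direction, the
class field towers of Golod and Shafarevich \cite{GS} contain fields of
arbitrarily large degree with the same root discriminant.

Such fields are believed to be rare, and their Galois groups are known to be
far from abelian. Leshin \cite{Leshin} proved that only finitely many Galois
fields of bounded root discriminant are solvable of a given derived length.
Rouse and Thorne \cite{RT} proved that the Galois group of a large field of
small root discriminant has an irreducible representation of large degree.
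Their sharper result comes from a count of Artin representations. Let
$M_K(r,Q)$ be the number of isomorphism classes of irreducible Artin
representations $\rho$ of $K$ of degree $r$ whose conductor
\[
q(\rho)=D_K^{\,r}\,\N\mff(\rho)
\]
is at most $Q$. Assuming the Artin Conjecture and the Generalized Riemann
Hypothesis, they showed that
\begin{equation}\label{eq:RT}
\log M_K(r,Q)\ll r^3[K:\Q]\log^2Q\qquad(\log Q>r[K:\Q]).
\end{equation}
The range relevant to fields of small discriminant is that in which
$r\to\infty$ while the \emph{root conductor} $Q^{1/r}$ stays bounded. There
\eqref{eq:RT} reads $\log M_K(r,Q)\ll r^5$.

The unconditional results we know of concern a fixed degree. Anderson, Blasius,
Coleman and Zettler \cite{ABCZ} proved that $M_K(r,Q)$ is finite. For fixed $r$
and $K$, Jordan's theorem and class field theory give a bound polynomial in
$Q$, but Jordan's constant has size about $r!$. For odd two-dimensional
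representations of $\Q$ one can use modular forms, as in the work of Duke
\cite{Duke} and of Michel and Venkatesh \cite{MV}. In this paper we give an
unconditional bound which is uniform in every parameter.

Let $B(r)$ be the largest divisor of $r$ of the form $p^j$, with $p$ prime and
$0\le j\le3$. Thus $B(r)\le r$ always, and $B(r)\le8$ when $r$ is a power of
$2$.

\begin{theorem}\label{thm_main}
There is an absolute constant $C_1$ with the following property. For every
number field $K$, every $r\ge1$ and every $Q\ge1$, with $n=r[K:\Q]$, we have
\begin{equation}\label{eq:main}
M_K(r,Q)\le\exp\Big(C_1(\log 3n)^{C_1}\,B(r)\,(n+\log Q)\Big).
\end{equation}
\end{theorem}

In the range of \eqref{eq:RT}, and apart from the power of $\log 3n$, this
replaces $r^3[K:\Q]\log^2Q$ by $B(r)\log Q$.

\begin{remark}
We have not been able to remove the factor $B(r)$. It comes from one family:
representations induced from a primitive representation whose image normalizes
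a Heisenberg $p$-group with $p$ large. The basic example has degree $p$ and
projective image $\F_p^2\rtimes\SL_2(\F_p)$. We also do not obtain a bound
$Q^{O(1)}$ with an absolute exponent. That would contain the corresponding open
problem for the number of $S_n$-fields of bounded discriminant.
\end{remark}

The proof uses no $L$-functions. We write $\rho$ as induced from a primitive
representation of degree $m$, and recover the projective image of the latter
from its action on the generalized Fitting subgroup. This breaks the problem
into at most $\log_2m$ pieces. The alternating pieces give number fields of
degree about $n$, which we count by a theorem of Couveignes \cite{C}. Every
other piece is a homomorphism to a group of order at most
$\exp((\log 3m)^{O(1)})$. Such a group may have no permutation representation
of degree much below $m^2$, so we count these homomorphisms by applying the
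geometry of numbers to a linear or projective representation.

Counting fields by the values of invariant polynomials is an idea of Ellenberg
and Venkatesh \cite{EV}. It was developed further by Dummit \cite{Dummit}, by
Lemke Oliver and Thorne \cite{LOT}, and by Lemke Oliver \cite{LO1,LO2}. What we
need is a version for an arbitrary rational representation, in which both the
degrees of the invariants and the constants are under control. This is
Proposition~\ref{prop_linear}.

A simple example shows that exponential growth in $n$ does occur. Let $F$ have
degree $n$ and root discriminant at most $R$. Square roots of units give at
least $2^{n/2}$ characters of $F$ of order at most $2$, with conductor dividing
$4$. Inducing them to $\Q$ gives at least $2^{n/2}/n$ representations, not
necessarily irreducible, of degree $n$ and conductor at most $(4R)^n$.

A variant of this example shows that Theorem~\ref{thm_main} is close to best
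possible for unramified representations. Let $a_K(r)$ be the number of
irreducible Artin representations of $K$ of degree $r$ which are unramified at
every finite prime. The conditional bound \eqref{eq:RT} gives
$\log a_K(r)\ll_K r^5$; compare \cite[Corollary 1.3]{RT}.

\begin{corollary}\label{cor_unram}\
\begin{enumerate}
\item For fixed $K$ we have $a_K(r)\le\exp(r^{2+o(1)})$ as $r\to\infty$. If $r$
runs through integers whose prime factors are at most $r^{o(1)}$, then
$a_K(r)\le\exp(r^{1+o(1)})$.
\item There is a quartic field $K$ such that $a_K(r)\ge2^r$ for infinitely many
powers $r$ of $2$.
\item If $K\ne\Q$ and $Q\ge16$, then the number of irreducible Artin
representations of $K$, of all degrees, with conductor at most $Q$ is at most
$\exp\big(C_2(\log Q)^2(\log\log Q)^{C_2}\big)$, where $C_2$ is absolute.
\end{enumerate}
\end{corollary}

Our second theorem counts the Galois fields themselves. Lemke Oliver \cite{LO2}
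showed that the number of Galois fields with a given group of order $n$ and
discriminant at most $X$ is bounded by a power of $X$ with exponent
$O(n^{-1/2})$. At $X=R^n$ this power is $\exp(O(\sqrt n))$. For solvable groups
we can do much better.

\begin{theorem}\label{thm_solv}
For every $R\ge2$ there is a constant $C(R)$ such that, for $n\ge16$, the
number of solvable Galois extensions $L/\Q$ with $[L:\Q]\le n$ and
$\rd_L\le R$ is at most
\[
\exp\big(n^{C(R)/\log\log n}\big).
\]
\end{theorem}

\begin{remark}
Shafarevich \cite{Sh} asked whether Galois groups with restricted ramification
are topologically finitely generated. This remains open (see \cite{PS} for
recent discussion), and we do not settle it. By a theorem of Lubotzky
\cite{Lub}, a positive answer would give the bound $n^{O(\log n)}$ in
Theorem~\ref{thm_solv}, with no solvability hypothesis.
\end{remark}

All number fields lie in a fixed algebraic closure of $\Q$, and all
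homomorphisms from Galois groups are continuous. We write $G_F$ for the
absolute Galois group of $F$, and $G_{F,S}$ for its largest quotient unramified
at the finite primes outside $S$. The absolute norm of an ideal is $\N\mfa$.
The \emph{house} of an algebraic number is the largest absolute value of its
conjugates. Implied constants are absolute, except in Section~\ref{sec_solv},
where they may depend on $R$.

Section~\ref{sec_background} collects the facts we need about number fields and
simple groups. Theorem~\ref{thm_main} and Corollary~\ref{cor_unram} are proved
in Section~\ref{sec_main}, and Theorem~\ref{thm_solv} in
Section~\ref{sec_solv}.

\section{Background on conductors, discriminants, and simple groups}
\label{sec_background}

Let $\sigma$ be an Artin representation of $F$ on a space $V$. The exponent of
$\mfp$ in the Artin conductor $\mff(\sigma)$ is
\begin{equation}\label{eq:cond}
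f_\mfp(\sigma)=\int_{-1}^\infty\codim V^{G^u}\,du,
\end{equation}
where $G^u$ are the ramification groups at $\mfp$ in the upper numbering. In
particular
\begin{equation}\label{eq:cond_rank}
f_\mfp(\sigma)\ge\rank(\sigma(g)-1)
\quad\text{for every $g$ in an inertia group at $\mfp$.}
\end{equation}
The quantity $q(\sigma)=D_F^{\dim V}\N\mff(\sigma)$ is unchanged by induction.
For these facts see \cite[Chapter VII]{N}.

For a finite set $S$ of finite primes of $F$, put
\[
w(F,S)=[F:\Q]+\log D_F+\sum_{\mfp\in S}\log\N\mfp .
\]

\begin{lemma}\label{lem_fields}
Let $F$ be a number field of degree $d$, and let $Y\ge1$.
\begin{enumerate}
\item Every nonzero ideal $\mfa$ contains a $\Q$-basis of $F$ whose elements
have house at most $\sqrt d\,(D_F\N\mfa)^{1/d}$.
\item At most $(3Y)^d$ integers of $F$ have house at most $Y$.
\item At most $2^dY^2$ integral ideals have norm at most $Y$. At most
$8^dD_FY^3$ characters $\chi:G_F\to\C^\times$ have $\N\mff(\chi)\le Y$.
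\item Let $E/F$ have degree $k$, and let $s(\mfp)$ be the number of
$F$-embeddings of $E$ moved by an inertia group at $\mfp$. Then
\[
\log D_E\le(1+\log_2k)\Big(k\log D_F+\sum_\mfp s(\mfp)\log\N\mfp\Big).
\]
In particular, if $E/F$ is unramified outside $S$, and $S_E$ is the set of
primes above $S$, then $w(E,S_E)\le(2+\log_2k)\,k\,w(F,S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Give $F\otimes\R$ the norm $|x|^2=\sum_\tau|\tau x|^2$, the sum being over
all complex embeddings. The lattice dual to $\mfa$ is isometric to a fractional
ideal of norm $(D_F\N\mfa)^{-1}$. By the inequality of arithmetic and geometric
means, its nonzero vectors have length at least $\sqrt d\,(D_F\N\mfa)^{-1/d}$.
Now apply the transference inequality
$\lambda_d(\Lambda)\lambda_1(\Lambda^*)\le d$ of Banaszczyk \cite{Ban}.

(2) The house extends to a norm on $F\otimes\R$, for which distinct integers
are at distance at least $1$. Comparing volumes gives the bound $(2Y+1)^d$.

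(3) The number of ideals is at most $Y^2\zeta_F(2)\le2^dY^2$. By Minkowski's
bound the class number is therefore at most $2^dD_F$, and the narrow ray class
group modulo $\mathfrak m$ has order at most $4^dD_F\N\mathfrak m$. Sum over
$\mathfrak m$.

(4) Let $e_\mfp$ be the ramification index of $\mfp$ over $\Q$. A prime
$\mathfrak P\mid\mfp$ with ramification index $e>1$ occurs in the different of
$E/F$ with exponent at most
$e-1+v_{\mathfrak P}(e)\le e(1+e_\mfp\log_2k)$. So $\mfp$ occurs in the
relative discriminant with exponent at most $s(\mfp)(1+e_\mfp\log_2k)$.
Finally, $s(\mfp)e_\mfp\le s(\mfp)+k(e_\mfp-1)$, and
$\sum_\mfp(e_\mfp-1)\log\N\mfp\le\log D_F$.
\end{proof}

Couveignes \cite[Theorem 2]{C} proved that, for $k$ larger than an absolute
constant, there are at most $k^{O(k\log^3k)}X^{O(\log^3k)}$ fields of degree
$k$ and discriminant at most $X$. Together with Schmidt's bound \cite{Schmidt}
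for the remaining degrees, this gives
\begin{equation}\label{eq:couveignes}
\log\#\{E:[E:\Q]\le k,\ D_E\le X\}\ll(\log3k)^4(k+\log X)
\end{equation}
for all $k,X\ge1$.

We need two facts about finite simple groups, both of which rest on the
classification. The first is a theorem of Liebeck and Shalev
\cite[Theorem 1.1]{LS}: if $\mathcal C$ is a nontrivial conjugacy class of a
nonabelian finite simple group $T$, then every element of $T$ is a product of
$O(\log|T|/\log|\mathcal C|)$ elements of $\mathcal C$. The second can be read
off from the tables of smallest character degrees.

\begin{lemma}\label{lem_simple}
Let $T$ be a nonabelian finite simple group, other than $A_k$ with $k\ge9$.
Suppose that a perfect central extension of $T$ has a nontrivial complex
representation of degree $m$. Then $\log|T|\ll\log^2m$ and
$|\Out(T)|\ll\log|T|$, and $T$ has a faithful representation over $\Q$ of
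degree $O(m)$.
\end{lemma}

\begin{proof}
We may ignore finitely many groups, so let $T$ be of Lie type, of rank $l$ over
$\F_q$, and without exceptional Schur multiplier. The bound for $\Out(T)$ is
standard. The least degree $m_0\le m$ of a nontrivial irreducible character of
the covering group is given by Tiep and Zalesskii \cite{TZ} for the classical
groups and by L\"ubeck \cite{Lue} for the exceptional ones. In all cases
$\log m_0\gg l\log q$, while $\log|T|\ll l^2\log q$.

The same tables show that $T$ itself has a nontrivial irreducible character
$\chi$ with $\chi(1)\ll m_0$ and $[\Q(\chi):\Q]\ll1$, as follows.
\begin{itemize}
\item For $\mathrm{PSL}_j(q)$ and $\mathrm{PSU}_j(q)$ we have
$m_0\asymp q^{j-1}$. For $\mathrm{P}\Omega^\pm_{2j}(q)$ we have
$m_0\asymp q^{2j-3}$, and for $\Sp_{2j}(q)$ with $q$ even we have
$m_0\asymp q^{2j-1}$. In these cases take the smallest nontrivial unipotent
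character, which is rational valued.
\item For $\mathrm{PSp}_{2j}(q)$ with $q$ odd we have $m_0=(q^j-1)/2$. Take a
Weil character whose degree $(q^j\pm1)/2$ is odd. Its field of values is at
most quadratic.
\item For $\Omega_{2j+1}(q)$ with $q$ odd and $j\geq 3$, and for the
exceptional groups, there are $O(1)$ characters of degree $m_0$, and they are
characters of $T$. Take any of them.
\end{itemize}
By the Benard--Schacher theorem \cite{BS}, the Schur index of $\chi$ divides
the number of roots of unity in $\Q(\chi)$, so it is also $O(1)$. Hence $\chi$
occurs in a rational representation of degree $O(m)$.
\end{proof}

\section{Proof of Theorem \ref{thm_main}}\label{sec_main}

We begin by counting homomorphisms to a fixed finite group. The essential
feature of the next bound is that it is linear in the degree $N$.

\begin{proposition}\label{prop_linear}
Let $A$ be a finite subgroup of $\GL_N(\Q)$, let $F$ be a number field of
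degree $d$, and let $S$ be a finite set of primes of $F$. Then
\[
\log|\Hom(G_{F,S},A)|\ll N\,\big(\log(3d|A|)\big)^6\,w(F,S).
\]
\end{proposition}

\begin{proof}
We may assume that $\lambda:=\log_2|A|\ge1$. Put $\mathcal L=\log(3d|A|)$ and
$w=w(F,S)$. After discarding constituents we have a faithful representation
$V=V_1\oplus\dots\oplus V_t$, where $t\le\lambda$ and each $V_i$ is irreducible
over $\Q$, of degree $N_i\le|A|$.

In each $V_i$ choose an $A$-stable lattice, and an invariant inner product for
which the shortest nonzero lattice vector has length $1$. By Minkowski's
theorem, applied to the lattice and its dual, the dual lattice has a nonzero
vector of length at most $N_i$. By irreducibility, the orbits of these two
vectors span $V_i$ and $V_i^*$. So $V$ is spanned by lattice vectors of length
$1$, and $V^*$ by dual lattice vectors of length at most $|A|$.

\medskip
{\bf A well separated orbit.}
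Let $g\ne1$, and choose $i$ such that $g$ acts nontrivially on $V_i$. The
normal closure of $g$ is generated by at most $\lambda$ conjugates of $g$, and
it fixes no nonzero vector of $V_i$. Hence $g-1$ has rank at least
$N_i/\lambda$ on $V_i$. The eigenvalues of $g$ other than $1$ fall into
complete sets of primitive $j$th roots of unity with $j\geq 2$, and such a set
has mean $\mu(j)/\varphi(j)\le1/2$. Therefore
\[
1-\frac{\tr(g\mid V_i)}{N_i}\ge\frac1{2\lambda}.
\]
Let $x\in V\otimes\R$ be a random vector whose components $x_i$ are independent
rotation invariant Gaussians with $\mathbb E|x_i|^2=1$. Then
$\mathbb E|x|^2=t$ and $\mathbb E|gx-x|^2\ge1/\lambda$. A nonnegative quadratic
form $\xi$ in Gaussian variables satisfies
$\mathbb E\xi^2\le3(\mathbb E\xi)^2$. So the Paley--Zygmund inequality shows
that $|gx-x|^2\ge1/(2\lambda)$ with probability at least $1/12$.

Take $k=\lceil24\lambda\rceil$ independent copies of $x$, and regard them as
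one vector in $W\otimes\R$, where $W=V^k$. The probability that some $g\neq 1$
fails the last inequality in every copy is at most $|A|(11/12)^k<1/4$. With
probability at least $1/2$ the vector has squared length at most $2kt$. After
rescaling, we obtain a unit vector $u\in W\otimes\R$ such that
\begin{equation}\label{eq:separated}
|gu-u|^2\ge\frac1{100\lambda^3}\qquad\text{for all }g\ne1.
\end{equation}

\medskip
{\bf Invariants of low degree.}
Put $\delta=\lceil400\lambda^4\rceil$, and consider the matrix
\[
\bigg(\Big(\frac{1+\langle gu,hu\rangle}2\Big)^{\delta}\bigg)_{g,h\in A}.
\]
Its diagonal entries are $1$. By \eqref{eq:separated} its other entries lie
between $0$ and $e^{-\lambda}<1/|A|$, so it is invertible. Hence there is a
real polynomial $P$ of degree at most $\delta$ with $P(u)=1$ and $P(gu)=0$ for
$g\ne1$. If $\ell$ is an affine function vanishing at $u$, then the invariant
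$\sum_g(\ell P^2)\circ g$ has differential $d\ell$ at $u$. So the differentials
at $u$ of the invariants of degree at most $2\delta+1$ span $W^*\otimes\R$.

Let $M=\dim W\ll\lambda N$; note that also $M\ll\lambda^2|A|$. Choose a basis
$y_1,\dots,y_M$ of $W^*$ consisting of dual lattice vectors of length at most
$|A|$. The sums $\sum_g y^\alpha\circ g$, where $y^\alpha$ is a monomial of
degree at most $2\delta+1$, span the invariants just considered. So among these
sums there are $f_1,\dots,f_M$ whose Jacobian determinant $J$ is not
identically zero. They have integer coefficients with respect to a basis of the
lattice $W_\Z\subset W$.

\medskip
{\bf The count.}
Let $\phi\in\Hom(G_{F,S},A)$, and let $L$ be the fixed field of its kernel. By
parts (4) and (1) of Lemma~\ref{lem_fields}, $L$ has a $\Q$-basis consisting of
algebraic integers of house at most $H$, where $\log H\ll\mathcal Lw/d$. For
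$\beta$ in this basis and $z\in W_\Z$ of length $1$, form
\[
\sum_{\tau\in\Gal(L/F)}\tau(\beta)\otimes\phi(\tau)z\ \in\
\mathcal O_L\otimes W_\Z .
\]
Each of these vectors satisfies
\begin{equation}\label{eq:twist}
\tau(v)=\phi(\tau)^{-1}v\qquad(\tau\in G_F),
\end{equation}
where on the left $\tau$ acts on the coefficients. They span $L\otimes W$ over
$L$, because the matrix $(\tau(\beta))$ has rank $[L:F]$. Choose a basis
$v_1,\dots,v_M$ from among them.

The vectors $v$ with $J(v)=0$, or with nontrivial stabilizer in $A$, lie on a
hypersurface of degree at most $2\delta M+|A|$. So some $v=\sum c_iv_i$, with
integers $0\le c_i\le2\delta M+|A|$, lies off this hypersurface. Under every
complex embedding of $L$ it has length at most
$M(2\delta M+|A|)|A|H=\exp(O(\mathcal Lw/d))$.

By \eqref{eq:twist} the numbers $f_j(v)$ are integers of $F$, and their houses
are at most $\exp(O(\delta\mathcal Lw/d))$. By Lemma~\ref{lem_fields}(2) there
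are at most $\exp(O(M\delta\mathcal Lw))$ possibilities for the tuple
$(f_1(v),\dots,f_M(v))$. By B\'ezout's theorem each tuple comes from at most
$(2\delta+1)^M$ points $v\in\overline\Q\otimes W$ with $J(v)\ne0$. Since $v$
has trivial stabilizer, it determines $\phi$ through \eqref{eq:twist}. As
$M\delta\ll N\mathcal L^5$, the proposition follows.
\end{proof}

We also need a version for projective representations.

\begin{proposition}\label{prop_proj}
Let $e\ge3$, let $\widetilde A$ be a finite subgroup of $\GL_N(\Q(\zeta_e))$
containing the group $\mu_e$ of scalars, and put $A=\widetilde A/\mu_e$. Then,
for $F$, $d$ and $S$ as above,
\[
\log|\Hom(G_{F,S},A)|\ll
e^3N\,\big(\log(3d|\widetilde A|)\big)^{10}\,w(F,S).
\]
\end{proposition}

\begin{proof}
Put $\mathcal L=\log(3d|\widetilde A|)$ and $F_1=F(\zeta_e)$, and let $d_1$ be
the degree of $F_1$. Let $S_1$ be the set of primes of $F_1$ which lie above
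$S$ or divide $e$, and let $\mfs$ be their product. Choose an integer $a$ of
$F_1$ with valuation exactly $1$ at each prime of $S_1$. By
Lemma~\ref{lem_fields}(1) we may reduce $a$ modulo $\mfs^2$ until its house is
at most $d_1^{3/2}(D_{F_1}\N\mfs^2)^{1/d_1}$.

Let $F_2=F_1(a^{1/e})$, and let $S_2$ be the set of primes of $F_2$ dividing
$a$. Then $[F_2:F]\le e^2$, and two applications of Lemma~\ref{lem_fields}(4)
give
\[
w(F_2,S_2)\ll e^2\mathcal L^4\,w(F,S).
\]

Let $\phi\in\Hom(G_{F,S},A)$. The obstruction to lifting $\phi|_{G_{F_1}}$ to
$\widetilde A$ lies in $H^2(G_{F_1},\mu_e)=\Br(F_1)[e]$. It vanishes at the
infinite places, which are complex, and at the primes where $\phi$ is
unramified. Each prime of $S_1$ is totally ramified of degree $e$ in $F_2$. So
over $F_2$ the obstruction vanishes at every place, and hence vanishes. We
obtain a lift $\widetilde\phi:G_{F_2}\to\widetilde A$.

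At a prime $\mfp\notin S_2$ the lift maps inertia into $\mu_e$, and
$\mfp\nmid e$. So on inertia it agrees with the $j_\mfp$th power of the Kummer
character of a uniformizer, for some integer $j_\mfp$ which we may take to be
$0$ for almost all $\mfp$. By Minkowski's bound there is $b\in F_2^\times$ with
$(b)=\mfa\prod\mfp^{-j_\mfp}$, where $\mfa$ is integral and
$\N\mfa\le D_{F_2}^{1/2}$. Multiplying $\widetilde\phi$ by the Kummer character
of $b$ gives a lift which is unramified outside $S_2$ and the primes dividing
$\mfa$.

There are at most $\exp(O(w(F_2,S_2)))$ choices for $\mfa$. For each of them we
apply Proposition~\ref{prop_linear} to $\widetilde A$, which has a faithful
rational representation of degree at most $eN$. This gives the stated bound for
the number of restrictions $\phi|_{G_{F_2}}$. Finally, $G_F$ is generated by
$G_{F_2}$ and at most $2\log_2e$ further elements, so each restriction has at
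most $|A|^{2\log_2e}$ extensions.
\end{proof}

We turn to the group theory. A finite irreducible subgroup of $\GL_m(\C)$ is
\emph{primitive} if its natural representation is not induced from a proper
subgroup. The description of such groups by the generalized Fitting subgroup is
classical; see for example Collins \cite{Collins}. What we add is a comparison
with the quantity
\[
\|g\|:=\rank(g-1),
\]
which controls conductors by \eqref{eq:cond_rank}. It is invariant under
conjugation and inversion, and $\|gh\|\le\|g\|+\|h\|$. So a commutator
$[g,h]=ghg^{-1}h^{-1}$ satisfies $\|[g,h]\|\le2\|g\|$.

Let $\Pi\cong\F_p^{2a}$ be the subgroup of $\PGL(\C[\F_p^a])$ generated by the
translations and by multiplication by additive characters, and let $A_{p,a}$ be
its normalizer.

\begin{lemma}\label{lem_clifford}
We have $\log|A_{p,a}|\ll\log^2(p^a)$, and $A_{p,a}=\widetilde A/\mu_{2p}$ for
a finite subgroup $\widetilde A$ of $\GL_{p^a}(\Q(\zeta_{2p}))$. If $p$ is odd,
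then $A_{p,a}$ acts faithfully on a set of size $p^{2a}$.
\end{lemma}

\begin{proof}
Commutators of lifts define a nondegenerate alternating form on $\Pi$. It
follows that $\Pi$ is its own centralizer, and that $A_{p,a}/\Pi$ embeds in
$\Sp_{2a}(\F_p)$. This gives the bound on the order.

Each nontrivial element of $\Pi$ has a lift $x$ of order $p$ with entries in
$\Q(\zeta_{2p})$. Let $x'$ act on the $\zeta_p^j$-eigenspace of $x$ by
$\zeta_p^{j^2}$ if $p$ is odd, and by $i^j$ ($j=0,1$) if $p=2$. Then $x'$ has
entries in the same field, normalizes $\Pi$, and induces a nontrivial
transvection along $x$. Let $\widetilde A$ be generated by $\mu_{2p}$ and all
the $x$ and $x'$. Transvections generate $\Sp_{2a}(\F_p)$, so $\widetilde A$
maps onto $A_{p,a}$. The determinant of each element of $\widetilde A$ is a
root of unity, so the scalars in $\widetilde A$ are exactly $\mu_{2p}$.

If $p$ is odd, the involution induced by $-1$ on $\F_p^a$ inverts $\Pi$, and
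its centralizer is a complement to $\Pi$. The action on the cosets of this
complement is faithful.
\end{proof}

\begin{lemma}\label{lem_primitive}
Let $G\subset\GL_m(\C)$ be finite and primitive, with $m\ge2$, and let $Z$ be
its subgroup of scalars. There are at most $\log_2m$ homomorphisms $\pi$ from
$G$ whose kernels intersect in $Z$, each of one of the following types.
\begin{enumerate}[(a)]
\item $\pi:G\to A_{p,a}$, where $p^a\mid m$. If $\pi(g)\ne1$, then
$\|g\|\ge m/4$.
\item $\pi:G\to\Aut(T)\wr S_t$, where $t\le\log_2m$, and $T$ and $m$ satisfy
the hypotheses of Lemma~\ref{lem_simple}. If $\pi(g)\ne1$, then
$\|g\|\gg m/\log^2m$.
\item $\pi:G\to S_k\wr S_t\subset S_{kt}$, with transitive image, where
$9\le k\le m+1$ and $t\le\log_2m$. The permutation $\pi(g)$ moves
$O(\|g\|\log^2m)$ points.
\end{enumerate}
Moreover, $G/Z$ has at most $\exp(O(m\log^8(3m)))$ irreducible projective
representations.
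\end{lemma}

\begin{proof}
By Clifford's theorem, $\C^m$ is isotypic for every normal subgroup of $G$. In
particular, abelian normal subgroups lie in $Z$. The generalized Fitting
subgroup $F^*(G)$ is the central product of the groups $O_p(G)$ and of the
components of $G$, which are quasisimple. It contains its own centralizer
\cite[\S31]{Asch}, so that centralizer is $Z$. An irreducible constituent of
$\C^m$ for $F^*(G)$ is a tensor product of irreducible representations of these
central factors. Hence at most $\log_2m$ of the factors are not scalar, and no
component fixes a nonzero vector. We take one homomorphism for each nonscalar
$O_p(G)$, and one for each conjugacy class of components. Its kernel will be
the centralizer of the factors in question.

Suppose that $P=O_p(G)$ is not scalar. If $P$ had class $c\ge3$, the $(c-1)$st
term of its lower central series would be abelian, hence central, which is
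absurd. So $P$ has class $2$. If its commutator subgroup, which is cyclic, has
order $p^s$, then $P/Z(P)$ has exponent $p^s$. The $p^{\lceil s/2\rceil}$th
powers generate an abelian normal subgroup of $G$, so they are central, and
therefore $s=1$. Thus $P/Z(P)$ is a symplectic space $\F_p^{2a}$. The
irreducible constituent $U$ of $P$ has degree $p^a$, and in a suitable basis
the image of $P$ in $\PGL(U)$ is $\Pi$. The action of $G$ on the algebra
spanned by $P$, which is $\operatorname{End}(U)$, gives $\pi:G\to A_{p,a}$.

If $\pi(g)\ne1$, then $x=[g,h]\ne1$ for some $h\in P$. Either $x$ is a
nontrivial scalar, or $[x,h']$ is a nontrivial scalar for some $h'\in P$. In
both cases $m\le4\|g\|$. This gives (a).

Now consider a conjugacy class of $t$ components, each with simple quotient
$T$. Conjugation gives $\pi:G\to\Aut(T)\wr S_t$. Let $Y$ be one of these
components, and suppose that $g$ does not centralize $Y$. If $g$ does not even
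normalize $Y$, then for any $h\in Y$ the element $[g,h]$ normalizes $Y$ and
acts on it as $h^{-1}$ does. So in that case, at the cost of doubling $\|g\|$,
we may replace $g$ by an element inducing any inner automorphism of $Y$ that we
wish.

We may therefore assume that $g$ induces a nontrivial automorphism of $Y$.
Since $Y$ is perfect, $x=[g,h]\in Y$ is noncentral for some $h\in Y$. If $j$
conjugates of $x$ generate $Y$ modulo its center, then they generate $Y$. As
$Y$ fixes no nonzero vector, we get
\begin{equation}\label{eq:generate}
m\le j\|x\|\le2j\|g\|.
\end{equation}
We can always take $j\le\log_2|T|$. With Lemma~\ref{lem_simple}, this gives (b)
unless $T=A_k$ with $k\ge9$.

In that remaining case $\Aut(T)=S_k$, and $k\le m+1$ because the least degree
of a nontrivial projective representation of $A_k$ is $k-1$. Suppose that $g$
moves $s>0$ of the $k$ points belonging to $Y$. By the reduction above, applied
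with an $h$ moving all $k$ points, we may assume that $g$ normalizes $Y$. We
claim that $s\ll\|g\|\log k$. This is clear if $s\le8$, so let
$b=\lfloor s/9\rfloor\ge1$. Taking alternate points in the cycles of $g$, we
find $3b$ points which form a set disjoint from its image under $g$. Let
$h\in Y$ act as a product of $b$ disjoint $3$-cycles on this set. Then
$x=[g,h]$ acts as a product of $2b$ disjoint $3$-cycles, and the class of this
permutation in $A_k$ has at least $4^b$ elements. Since $A_k$ has two
generators, the theorem of Liebeck and Shalev allows us to take
$j\ll(k\log k)/b$ in \eqref{eq:generate}. The claim follows. Summing over the
$t$ components gives (c).

For the last assertion put $\overline G=G/Z$, and let $H$ be the image in
$\overline G$ of the components of type (c). This is a direct product of
alternating groups, with $\log|H|\ll m\log^2(3m)$, and its Schur multiplier has
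order at most $m$. The quotient $\overline G/H$ embeds in a product of at most
$\log_2m$ groups of the form $A_{p,a}$, $\Aut(T)\wr S_t$ with $T$ as in (b), or
$(\Z/2)\wr S_t$. So $\log|\overline G/H|\ll\log^4(3m)$. Since $H$ is perfect,
the Hochschild--Serre spectral sequence gives
\[
|H^2(\overline G,\C^\times)|\le
|H^2(H,\C^\times)|\cdot|H^2(\overline G/H,\C^\times)|.
\]
The multiplier of a group of order $y$ has order at most $y^{\log_2y}$, by
Green's bound \cite{Green} applied to the Sylow subgroups. Each class in
$H^2(\overline G,\C^\times)$ accounts for at most $|\overline G|$ irreducible
projective representations, and the assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
In this proof $X\preceq Y$ means that $X\ll(\log3n)^{O(1)}Y$. Put
$\Theta=n+\log Q$.

Let $\rho$ be counted by $M_K(r,Q)$, and write $\rho=\Ind_{G_F}^{G_K}\sigma$,
where $\sigma$ is primitive of degree $m\mid r$. With $d=[F:\Q]$ we have
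\begin{equation}\label{eq:budget}
dm=n,\qquad m\log D_F+\log\N\mff(\sigma)\le\log Q.
\end{equation}
By \eqref{eq:couveignes}, the logarithm of the number of possible pairs $(m,F)$
is $\preceq\Theta$. So we fix $m$ and $F$ and count the possible $\sigma$. If
$m=1$, Lemma~\ref{lem_fields}(3) is enough.

Suppose then that $m\ge2$, and let $L$ be the fixed field of the kernel of the
projectivization of $\sigma$. By Lemma~\ref{lem_primitive}, $L$ is the
compositum of at most $\log_2m$ fields, each cut out by a homomorphism
$\pi\circ\sigma$. We show that the logarithm of the number of possibilities for
each of these fields is $\preceq B(r)\Theta$. The logarithm of the number of
possible targets of $\pi$ is $\preceq1$, so we may fix the target.

For types (a) and (b), let $S$ be the set of primes at which $\pi\circ\sigma$
ramifies. By \eqref{eq:cond_rank} and Lemma~\ref{lem_primitive}, every
$\mfp\in S$ satisfies $m\preceq f_\mfp(\sigma)$. So \eqref{eq:budget} gives
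\begin{equation}\label{eq:weight}
m\,w(F,S)\preceq\Theta.
\end{equation}
By Lemma~\ref{lem_fields}(3), the logarithm of the number of such sets $S$ is
$\preceq\Theta$. So we may fix $S$ too.

\medskip
{\bf Heisenberg type.}
By Lemma~\ref{lem_clifford} and Proposition~\ref{prop_proj} with $e=2p$,
\[
\log|\Hom(G_{F,S},A_{p,a})|\preceq p^{a+3}\,w(F,S).
\]
If $p$ is odd we may instead apply Proposition~\ref{prop_linear} to the
permutation representation, which replaces $p^{a+3}$ by $p^{2a}$. Since
$p^a\mid m$ and $m\mid r$, the better of the available factors is $O(mB(r))$.
By \eqref{eq:weight} we obtain a bound $\preceq B(r)\Theta$.

\medskip
{\bf Simple groups of small order.}
For type (b), take the rational representation of $T$ given by
Lemma~\ref{lem_simple}, induce it to $\Aut(T)$, and take $t$ copies. This is a
faithful rational representation of $\Aut(T)\wr S_t$ of degree $\preceq m$. The
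logarithm of the order of this group is $\preceq1$. So
Proposition~\ref{prop_linear} and \eqref{eq:weight} give a bound
$\preceq\Theta$.

\medskip
{\bf Alternating groups.}
For type (c), the field in question is the Galois closure over $F$ of an
extension $E/F$ of degree $kt\preceq m$. If a permutation group moves $s$
points, then one of its elements moves at least $s/2$ of them. So, in the
notation of Lemma~\ref{lem_fields}(4), Lemma~\ref{lem_primitive} and
\eqref{eq:cond_rank} give $s(\mfp)\preceq f_\mfp(\sigma)$. It follows from
Lemma~\ref{lem_fields}(4) and \eqref{eq:budget} that $\log D_E\preceq\log Q$.
Also $[E:\Q]\preceq n$. Now \eqref{eq:couveignes} gives a bound
$\preceq\Theta$.

\medskip
We have shown that the logarithm of the number of possible fields $L$ is
$\preceq B(r)\Theta$. For each $L$ that occurs, the last assertion of
Lemma~\ref{lem_primitive} shows that the logarithm of the number of possible
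projectivizations of $\sigma$ is $\preceq m$.

Finally, suppose that $\sigma$ and $\sigma'$ both satisfy \eqref{eq:budget} and
have the same projectivization. Then $\sigma'\cong\sigma\otimes\chi$ for a
character $\chi$. This character is trivial on every ramification group $G^u$
on which both $\sigma$ and $\sigma'$ are trivial. So \eqref{eq:cond} gives
$f_\mfp(\chi)\le f_\mfp(\sigma)+f_\mfp(\sigma')$, and hence
$\N\mff(\chi)\le Q^2$. By Lemma~\ref{lem_fields}(3) there are at most
$\exp(O(\Theta))$ such characters. Multiplying the numbers of choices proves
\eqref{eq:main}.
\end{proof}

The lower bound in the corollary uses a class field tower in which the $2$-rank
of the class group grows linearly. Towers of this kind were constructed by
Hajir \cite{Hajir}; we include a short construction.

\begin{proof}[Proof of Corollary \ref{cor_unram}]
Part (1) is Theorem~\ref{thm_main} with $Q=D_K^r$. For (3), we have
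$\rd_K\ge\sqrt3$ when $K\ne\Q$, so $q(\rho)\le Q$ forces $r[K:\Q]\ll\log Q$.
Now sum \eqref{eq:main} over $r$, using $B(r)\le r$.

For (2), let $K_0$ be an imaginary quadratic field in which at least $20$
primes ramify, none of them among $3,5,7,11,13$. Let $S$ be the set of primes
of $K_0$ above these five, so that $5\le|S|\le10$. By genus theory the
$S$-class group has $2$-rank at least $9$, and the group of $S$-units has
$2$-rank at most $11$. Since $9\ge2+2\sqrt{12}$, the Golod--Shafarevich
criterion \cite{Schoof} shows that $K_0$ has an infinite unramified
pro-$2$ extension in which $S$ splits completely. Put
$K=K_0(\sqrt{3\cdot5\cdot7\cdot11\cdot13})$.

Let $r=2^j$, and let $F/K_0$ be a Galois subextension of degree $r$ of this
tower. The $S$-units of $F$ modulo squares form a space of dimension at least
$6r$ over $\F_2$. Being a square at every prime above $2$ imposes at most $4r$
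linear conditions. If $u$ satisfies them, then $F(\sqrt u)/F$ is ramified at
most above $S$, and there tamely. As $K/K_0$ ramifies at every prime of $S$,
Abhyankar's lemma shows that $KF(\sqrt u)/KF$ is unramified. So $G_{KF}$ has at
least $2^{2r-1}$ unramified characters of order at most $2$.

The extension $KF/K$ is Galois and unramified of degree $r$. Hence each of
these characters occurs in the restriction of an irreducible unramified
representation of $G_K$, whose degree is a power of $2$ not exceeding $r$. One
representation accounts for at most $r$ characters. So for large $j$ there is
$i\le j$ with
\[
a_K(2^i)\ge\frac{2^{2r-1}}{r(j+1)}\ge2^r\ge2^{2^i}.
\]
Each $a_K(2^i)$ is finite, so $i$ tends to infinity with $j$.
\end{proof}

\section{Proof of Theorem \ref{thm_solv}}\label{sec_solv}

Let $\Omega$ be the compositum of all Galois number fields of root discriminant
at most $R$, and let $\Gamma=\Gal(\Omega/\Q)$. We first bound the abelian
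sections of $\Gamma$, by the argument with characters used in \cite{RT}.

\begin{lemma}\label{lem_ab}
If $\Delta$ is an open subgroup of $\Gamma$ of index $d$, then
$\log|\Delta^{\rm ab}|\ll d$.
\end{lemma}

\begin{proof}
Let $L/\Q$ be Galois and ramified at $p$, and let $u_p$ be its last upper
ramification break at $p$. The exponent of $p$ in $\rd_L$ is
$\int_{-1}^\infty(1-|G^u|^{-1})\,du$, which lies between $(u_p+1)/2$ and
$u_p+1$. So $\rd_L\le R$ implies $p^{u_p+1}\le R^2$. This last condition is
preserved under composita. Hence every number field in $\Omega$ has root
discriminant at most $R_1:=R^{2R^2}$.

Let $F$ be the fixed field of $\Delta$, and let $E\subset\Omega$ be a finite
abelian extension of $F$. By the conductor-discriminant formula, the mean of
$\log\N\mff(\chi)$ over the characters of $\Gal(E/F)$ is at most $d\log R_1$.
So at least half of these characters have $\N\mff(\chi)\le R_1^{2d}$, and
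Lemma~\ref{lem_fields}(3) gives $[E:F]\le2\cdot8^dR_1^{7d}$.
\end{proof}

A solvable group can act transitively on the nonzero vectors of a module. The
next lemma shows that the solvable quotients of $\Gamma$ are very far from
doing so.

\begin{lemma}\label{lem_orbit}
Let $n\ge16$, and let $M$ be an irreducible $\F_p[\Gamma]$-module with
$|M|\le n$, on which $\Gamma$ acts through a solvable group. Then some nonzero
vector of $M$ has an orbit of size at most $n^{O(1/\log\log n)}$. Moreover,
\[
\log|H^1(\Gamma,M)|\le n^{O(1/\log\log n)}.
\]
\end{lemma}

\begin{proof}
Write $M=\Ind_\Delta^\Gamma W$, where $W$ is an irreducible
$\F_p[\Delta]$-module not induced from a proper subgroup. Let
$d=[\Gamma:\Delta]$, let $H$ be the image of $\Delta$ in $\GL(W)$, and let $Z$
be a maximal abelian normal subgroup of $H$. By Clifford's theorem $W$ is
isotypic for $Z$, so $Z$ spans a field $\F_q$ and is cyclic. Put
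$f=\dim_{\F_q}W$. Then
\begin{equation}\label{eq:Z1}
|Z|<q\le n^{1/(df)}.
\end{equation}

Let $H_0$ be the centralizer of $Z$ in $H$. The group $H/H_0$ embeds in
$\Gal(\F_q/\F_p)$, so it is cyclic of some order $a\le\log_2n$. By
Lemma~\ref{lem_ab} we also have $\log a\ll d$.

Let $\Phi$ be the Fitting subgroup of $H_0$. By the maximality of $Z$, every
abelian subgroup of $H_0$ which is normal in $H$ lies in $Z$. So $\Phi$ has
center $Z$ and, as in the proof of Lemma~\ref{lem_primitive}, class at most
$2$. Representatives of the cosets of $Z$ in $\Phi$ are eigenvectors for
conjugation by $\Phi$, with distinct characters. They are therefore linearly
independent over $\F_q$, and $[\Phi:Z]\le f^2$.

Since $H_0$ is solvable, $H_0/Z$ acts faithfully on $\Phi$, and it acts
trivially on $Z$. Modulo $Z$, the group $\Phi$ has a generating set of size at
most $2\log_2f$. The image of a generator $x$ under an element of $H_0$ lies in
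one of at most $f^2$ cosets of $Z$. It has the same $j$th power as $x$, where
$j\le f^2$ is the order of $x$ modulo $Z$, and this leaves at most $j$ choices
in each coset. Hence
\[
\log[H_0:Z]\ll\log^2(2f).
\]

The preimage of $Z$ in $\Delta$ thus has index
$da[H_0:Z]\le\exp(O(df))$ in $\Gamma$. A second application of
Lemma~\ref{lem_ab} gives
\begin{equation}\label{eq:Z2}
\log|Z|\le\exp(O(df)).
\end{equation}
Let $c>0$ be small in terms of $R$. If $df\le c\log\log n$, then \eqref{eq:Z2}
gives $\log|Z|\le\sqrt{\log n}$. Otherwise we use \eqref{eq:Z1}. In both cases
$|Z|\le n^{O(1/\log\log n)}$. The orbit of a vector of $W$ has size at most
$d|H|=da[H_0:Z]|Z|$, and $d,a,f\le\log_2n$. This proves the first assertion.

Apply it to the dual of $M$. We obtain an embedding of $M$ in a permutation
module $\F_p[\Gamma/\Delta']$ of dimension $k\le n^{O(1/\log\log n)}$. The long
exact sequence in cohomology, Shapiro's lemma and Lemma~\ref{lem_ab} give
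\[
|H^1(\Gamma,M)|\le p^k\,|\Hom(\Delta',\F_p)|\le n^k\exp(O(k)),
\]
which proves the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_solv}]
A field $L$ counted in the theorem gives a chain
\[
\Gamma=N_0\supset N_1\supset\dots\supset N_s=\Gal(\Omega/L),
\qquad s\le\log_2n,
\]
of normal subgroups, coming from a chief series of $\Gal(L/\Q)$. We bound the
number of choices for $N_{i+1}$ when $N_i$ is given.

Put $G=\Gamma/N_i$. The quotient $M=N_i/N_{i+1}$ is an irreducible
$\F_p[G]$-module with $|M|\le n$, so there are at most $n^2$ choices for $p$
and $M$. The solvable group $G$ has a power-conjugate presentation with at most
$(\log_2n)^2$ relations. So there are at most $n^{(\log_2n)^2}$ choices for the
class of the extension $\Gamma/N_{i+1}$ in $H^2(G,M)$. Once this extension is
fixed, $N_{i+1}$ is the kernel of a lift of $\Gamma\to G$ to it, and there are
at most $|M|\,|H^1(\Gamma,M)|$ lifts.

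By Lemma~\ref{lem_orbit}, each step therefore allows at most
$\exp(n^{O(1/\log\log n)})$ choices. There are at most $\log_2n$ steps, and the
theorem follows.
\end{proof}

\end{document}
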